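# The maximum Waring rank is asymptotically the generic rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximum Waring rank of real or complex forms of degree $d\ge3$ in $n\ge4$ variables is $(1+o(1))\frac1n\binom{n+d-1}{d}$ as $n+d\to\infty$. This removes the factor 2 from the Blekherman–Teitler bound and determines the leading constant left open by De Paris. We prove the analogous statement for tensors of format $n\times\dots\times n$ of every order. For $n\times n\times n$ tensors we obtain $n^2/3+O(n)$, improving the estimate $n^2/3+O(n^{3/2})$ of Buczyński and Michałek.

## 1. Introduction

Let $K=\mathbb R$ or $\mathbb C$. The *Waring rank* of a form $F$ of degree $d$ is the least $r$ such that $F=\sum_{i=1}^r c_i\ell_i^d$, with scalars $c_i$ and linear forms $\ell_i$ over $K$. Let $r_{\max}(n,d)$ be its maximum over all forms of degree $d$ in $n$ variables. Let $t_{\max}(n,d)$ be the maximum tensor rank in $(K^n)^{\otimes d}$. Counting parameters gives

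$$
r_{\max}(n,d)\ge\nu(n,d):=\frac1n\binom{n+d-1}{d},\qquad
t_{\max}(n,d)\ge\tau(n,d):=\frac{n^d}{d(n-1)+1}.\tag{1}
$$

### Previous results

By the Alexander–Hirschowitz theorem [AH], a *general* complex form of degree $d\ge3$ has rank $r_{\rm gen}=\lceil\nu(n,d)\rceil$, with four exceptions. The Waring problem for *all* forms, that is, the determination of $r_{\max}$, has been open even asymptotically.

- Blekherman and Teitler [BT] proved $r_{\max}\le2r_{\rm gen}$ over both fields. The refinements in [BHMT] and, for real cubics, in [L] retain the asymptotic factor 2. The bounds of Jelisiejew [J] and Ballico–De Paris [BD] are better in some small cases but asymptotically weaker.
- Classically $r_{\max}(2,d)=d$. De Paris [D] proved $r_{\max}(3,d)=d^2/4+O(d)$ over $\mathbb C$. He raised the question of the leading constant $c_n$ in $r_{\max}(n,d)\sim c_nd^{n-1}$, expecting an error $O(d^{n-2})$. If the constant exists, the bounds above give $1/n!\le c_n\le 2/n!$.
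- Buczyński and Michałek [BM] recently proved $t_{\max}(n,3)=n^2/3+O(n^{3/2})$. They also treat rectangular three-way formats and all algebraically closed fields. They give no estimates for Waring rank or for tensors of higher order.

### New results

**Theorem A.** Let $n\ge4$ and $d\ge3$. Over $\mathbb R$ and over $\mathbb C$,

$$
\frac{r_{\max}(n,d)}{\nu(n,d)}\longrightarrow1\qquad\text{as }n+d\to\infty.
$$

More precisely:

1. For fixed $d$, we have $r_{\max}(n,d)=\dfrac{n^{d-1}}{d!}+O_d(n^{d-2})$. If $3\mid n$, then $r_{\max}(n,3)\le \frac{n^2}6+\frac{11n}2$.
2. For fixed $n$, we have $r_{\max}(n,d)=\dfrac{d^{n-1}}{n!}+O_n(d^{n-2}\log d)$. The logarithm can be omitted if $n=4$ or $n\ge8$. Moreover $r_{\max}(4,d)\le2\binom{\lceil d/2\rceil+3}{3}$.
3. For an absolute constant $C$, we have $r_{\max}(n,d)\le(1+\frac Cn+\frac Cd)\,\nu(n,d)$.

Thus $c_n=1/n!$ for every $n\ge4$. The hypothesis $n\ge4$ is necessary: over $\mathbb C$ the ratio tends to $2$ for $n=2$ and to $3/2$ for $n=3$.

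**Theorem B.** Let $n\ge2$ and $d\ge3$. Over $\mathbb R$ and over $\mathbb C$, we have $t_{\max}(n,d)/\tau(n,d)\to1$ as $n+d\to\infty$. More precisely:

1. For fixed $d$, we have $t_{\max}(n,d)=\dfrac{n^{d-1}}d+O_d(n^{d-2})$. If $3\mid n$, then $t_{\max}(n,3)\le \frac{n^2}3+8n$.
2. For an absolute constant $C$, we have $t_{\max}(n,d)\le(1+\frac Cd)\,\tau(n,d)$.

By (1), the error terms in A(1), A(2) and B(1) have the best possible order, except perhaps for the logarithm when $n=5,6,7$. We do not determine the maximum ranks exactly. Since (1) supplies all the lower bounds, only upper bounds need proof.

### Method

Our argument in Section 4 resembles the principle behind Teitler's criteria for Strassen's additivity conjecture [T, §1]. Suppose a subadditive invariant is bounded below by one that is additive on summands in independent variables. Then equality of the two invariants passes from the summands to the sum.

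Teitler applies this to the rank of one form and the dimension of its space of derivatives. Our argument is approximate and concerns whole spaces of forms. Our additive invariant is the parameter count. Our subadditive invariant is the least length of a *regular cancellation*, a notion from [BM]. The work lies in finding pieces on which the two nearly agree, and in assembling them as if they involved independent variables.

## 2. Regular cancellations

Let $Y$ be an open subset of a finite-dimensional $K$-vector space. Let $\varphi:Y\to W$ be a polynomial map whose image is closed under scalar multiplication. A *cancellation* of length $r$ is a tuple $(y_1,\dots,y_r)$ with $\sum\varphi(y_i)=0$. Its *tangent span* is $\sum_i\operatorname{im}d\varphi_{y_i}$. It is *regular* if its tangent span is $W$.

**Lemma 1** ([BM, Lemma 2.1]). *If there is a regular cancellation of length $r$, then every element of $W$ is a sum of $r$ elements of $\varphi(Y)$.*

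*Proof.* By the submersion theorem, the set of such sums contains a neighbourhood of $0$. It is also closed under scalar multiplication. ∎

Write $V=K^n$. For forms we take $\varphi(c,\ell)=c\ell^d\in S^dV$. When $c\ne0$, the image of its differential is $\ell^{d-1}V$.

For tensors we take $\varphi(v_1,\dots,v_d)=v_1\otimes\dots\otimes v_d$. A subspace

$$
v_1\otimes\dots\otimes v_{f-1}\otimes V\otimes v_{f+1}\otimes\dots\otimes v_d
$$

is called a *fibre in direction $f$*. The image of $d\varphi$ is the sum of the $d$ fibres determined by $(v_1,\dots,v_d)$.

We will also apply Lemma 1 after composing these maps with a linear quotient map.

## 3. Fixed degree

Put $h=3$ if $d=3$, and $h=d!$ if $d\ge4$. Put $k=h^{d-1}/d$. Decompositions similar to the following one appear in work of Derksen, Makam and Zuiddam on generic subrank [DMZ].

**Lemma 2.** *The space $(K^h)^{\otimes d}$ is a sum of $dk$ fibres, $k$ in each direction.*

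*Proof.* First let $d=3$, with indices taken modulo 3. For $l\in\mathbb Z/3$ take the fibres

$$
K^3\otimes(e_l+e_{l+1})\otimes e_l,\qquad
e_l\otimes K^3\otimes(e_{l+1}+e_{l+2}),\qquad
(e_{l+1}+e_{l+2})\otimes e_l\otimes K^3.
$$

A linear functional $T$ vanishing on all nine satisfies, for all $i,l$,

$$
T_{i,l,l}=-T_{i,l+1,l},\qquad T_{l,i,l+1}=-T_{l,i,l+2},\qquad T_{l+1,l,i}=-T_{l+2,l,i}.
$$

This system is invariant under adding 1 to all three indices. It gives

$$T_{011}=-T_{021}=T_{022}=-T_{122}.$$

Shifting the indices gives $T_{011}=-T_{122}=T_{200}=-T_{011}$. Hence $T_{011}=T_{021}=T_{022}=0$. The system also gives

$$
T_{011}=-T_{012}=T_{212},\qquad T_{022}=-T_{002}=T_{001},\qquad T_{021}=-T_{121}=T_{111}.
$$

The nine triples in this display represent all nine shift orbits, and the argument applies to their shifts as well. So $T=0$.

Now let $d\ge4$. We show by induction on $j$, for $3\le j\le d$, that $(K^h)^{\otimes j}$ is spanned by $h^{j-1}/j$ fibres in each direction.

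For $j=3$, write $K^h=K^3\otimes K^{h/3}$. Replace each fibre $K^3\otimes v\otimes w$ above by the $(h/3)^2$ fibres $K^h\otimes(v\otimes e_a)\otimes(w\otimes e_b)$, and do likewise in the other directions.

To pass from $j$ to $j+1\le d$, select $h^{j-1}/(j(j+1))$ fibres in each direction. This number is an integer because $j(j+1)\mid h$. For a selected fibre $L$, write $L\otimes K^h$ as a sum of $h$ fibres in direction $j+1$. For an unselected $L$, write it as the sum of the $h$ fibres $L\otimes e_a$. Each of the $j+1$ directions now has $h^j/(j+1)$ fibres. ∎

Spanning is a Zariski-open condition. So Lemma 2 holds for a general choice of the vectors defining the fibres.

Both maximum ranks are nondecreasing in $n$. To prove A(1) and B(1) we may therefore assume $n=ph$. Split the variables into independent blocks:

$$V=V_1\oplus\dots\oplus V_p,\qquad\dim V_i=h.$$

### Proof of Theorem A(1)

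Let $R\subset S^dV$ be spanned by the monomials having two factors, possibly equal, in the same block. Then

$$
S^dV/R=\bigoplus_{|I|=d}\ \bigotimes_{i\in I}V_i,
$$

where $I$ runs over subsets of $\{1,\dots,p\}$. For each $(d-1)$-element subset $J$ and each $1\le q\le k$, put

$$
\ell_{J,q}=\sum_{i\in J}u_{J,q,i},\qquad u_{J,q,i}\in V_i.
$$

By the pigeonhole principle, $\ell_{J,q}^d\in R$. These powers therefore form a cancellation in $S^dV/R$, whatever the vectors $u_{J,q,i}$ are.

For $j\notin J$ and $v\in V_j$ we have

$$
\ell_{J,q}^{d-1}v\equiv(d-1)!\,v\prod_{i\in J}u_{J,q,i}\pmod R.
$$

Hence, in the summand indexed by $I$, the tangent span contains $k$ fibres in each direction $j\in I$. They come from $J=I\setminus\{j\}$. Their defining vectors are independent parameters, so by Lemma 2 they span that summand for a general choice. There are finitely many $I$, so a general choice makes the cancellation regular.

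By Lemma 1, every form is congruent modulo $R$ to a form of rank at most

$$k\binom p{d-1}\le\frac{n^{d-1}}{d!}.$$

It remains to bound the rank on $R$. Since $d\ge3$, every element of $R$ can be written as $\sum_M Mv_M$. Here $v_M\in V$, and $M$ runs over the monomials of degree $d-1$ with two factors in the same block. There are at most $hn^{d-2}$ such $M$. By the polarization identity, a product of $d$ linear forms has rank at most $2^{d-1}$. Thus

$$
r_{\max}(n,d)\le\frac{n^{d-1}}{d!}+2^{d-1}h\,n^{d-2}.
$$

For $d=3$ we have $R=\sum_i(S^2V_i)V$, and each $S^2V_i$ has a basis of six squares. The identity $6\ell^2v=(\ell+v)^3-(\ell-v)^3-2v^3$ bounds the rank on $R$ by $18p$. The total is $3\binom p2+18p=n^2/6+11n/2$. ∎

### Proof of Theorem B(1)

Let $R$ be the sum of the blocks $V_{i_1}\otimes\dots\otimes V_{i_d}$ having a repeated index. For every ordered tuple $J=(j_1,\dots,j_{d-1})$ of distinct indices, choose $k$ general tensors of the form

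$$
u_1\otimes\dots\otimes u_{d-1}\otimes(w_1+\dots+w_{d-1}),\qquad u_f,w_f\in V_{j_f}.
$$

All of them lie in $R$, so they form a cancellation in $V^{\otimes d}/R$.

Let $i\notin J$. Varying the last factor along $V_i$ gives the fibre $u_1\otimes\dots\otimes u_{d-1}\otimes V_i$. Varying the factor $f<d$ along $V_i$ gives, modulo $R$, the fibre

$$
u_1\otimes\dots\otimes u_{f-1}\otimes V_i\otimes u_{f+1}\otimes\dots\otimes u_{d-1}\otimes w_f.
$$

Consider a block with distinct indices $(i_1,\dots,i_d)$. It receives $k$ fibres in direction $d$ from $J=(i_1,\dots,i_{d-1})$. It receives $k$ fibres in direction $f<d$ from the tuple obtained from this $J$ by replacing $i_f$ with $i_d$. These $d$ tuples are distinct, so the fibres are independently general. By Lemma 2 the cancellation is regular. Its length is

$$k\,p(p-1)\cdots(p-d+2)\le n^{d-1}/d.$$

For each pair of positions, the blocks whose indices agree in those positions are spanned by $hn^{d-2}$ coordinate fibres of $V^{\otimes d}$ in a third direction. Elements of a fibre have rank at most one. So every element of $R$ has rank at most $\binom d2hn^{d-2}$, and Lemma 1 gives the asymptotic bound. For $d=3$ the total is $3p(p-1)+27p=n^2/3+8n$. ∎

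## 4. A fixed number of variables

Let $m=n-1\ge3$. For a finite set $A\subset\mathbb N^m$, consider

$$
\varphi_A:K\times(K^\times)^m\to K^A,\qquad(c,z)\mapsto(cz^\alpha)_{\alpha\in A}.
$$

Let $\rho(A)$ be the least length of a regular cancellation for $\varphi_A$, with $\rho(\emptyset)=0$. Projection shows that $\rho$ is monotone under inclusion. The substitution $c\mapsto cz^\beta$ shows that it is invariant under translation. Lemma 4 below shows in particular that it is finite.

Say that a polynomial is *singular* at a point if it vanishes there together with its gradient. By duality, pairs $(c_i,z_i)$ with all $c_i\ne0$ form a regular cancellation exactly when the following hold for every polynomial $f$ with exponents in $A$:

- **(C)** $\sum_i c_if(z_i)=0$.
- **(R)** If $f$ is singular at every $z_i$, then $f=0$.

Let $D=\{\alpha\in\mathbb N^m:|\alpha|\le d\}$. Up to multinomial factors, $\varphi_D(c,z)$ lists the coefficients of $c(x_0+z_1x_1+\dots+z_mx_m)^d$. Lemma 1 gives

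$$r_{\max}(n,d)\le\rho(D).\tag{2}$$

Counting parameters gives the additive lower bound $\rho(A)\ge|A|/(m+1)$. We show that $\rho$ is subadditive and that this lower bound is nearly attained on suitable boxes.

The subadditivity proof is a toric degeneration, in the spirit of Viro's patchworking and Draisma's tropical approach to secant varieties [Dr].

**Lemma 3.** *Fix a coordinate $i$ and an integer $b$. Let $A'=\{\alpha\in A:\alpha_i<b\}$ and $A''=A\setminus A'$. Then $\rho(A)\le\rho(A')+\rho(A'')$.*

*Proof.* Take two independent groups of pairs $(c,z)$, of sizes $\rho(A')$ and $\rho(A'')$. Let $\Phi'$ and $\Phi''$ be the sums of $\varphi_A$ over the two groups.

For $t\ne0$, substitute $c\mapsto t^{2b-1}c$ and $z_i\mapsto t^{-2}z_i$ in the second group. This multiplies $\Phi''_\alpha$ by $t^{w(\alpha)}$, where $w(\alpha)=2b-1-2\alpha_i$. The weight $w$ is positive on $A'$ and negative on $A''$. After rescaling the target coordinates in $A''$, the total sum becomes

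$$
\Psi_t=\Big(\big(\Phi'_\alpha+t^{w(\alpha)}\Phi''_\alpha\big)_{\alpha\in A'},\ \big(t^{-w(\alpha)}\Phi'_\alpha+\Phi''_\alpha\big)_{\alpha\in A''}\Big).
$$

This is polynomial in $t$. At $t=0$ it is the direct sum, in independent variables, of the sum maps for $A'$ and $A''$. So $\Psi_0$ has a zero with surjective differential. By the implicit function theorem, so does $\Psi_t$ for small $t\ne0$. Undoing the rescalings gives a regular cancellation for $A$. ∎

Put $(L_1,\dots,L_m)=(2,\dots,2,m+1)$.

**Lemma 4.** *For $s\ge1$, the box $B_s=\prod_{i=1}^m\{0,\dots,L_is-2\}$ satisfies $\rho(B_s)\le2^{m-1}s^m$.*

*Proof.* Let $\pi(x)=(x-1)\cdots(x-s)$. For real $u$ near $0$, the equation $\pi(x)=u$ has $s$ distinct positive roots, which depend analytically on $u$. Lagrange interpolation gives

$$
\sum_{\pi(x)=u}\frac{x^j}{\pi'(x)}=\begin{cases}0,&0\le j\le s-2,\\1,&j=s-1.\end{cases}\tag{3}
$$

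Write $\Pi(z)=(\pi(z_1),\dots,\pi(z_m))$. The polynomials $x^j\pi(x)^a$ with $0\le j<s$ and $a\ge0$ comprise exactly one monic polynomial of each degree. Hence every $f$ with exponents in $B_s$ has a unique expansion

$$
f(z)=\sum_{\beta\in\{0,\dots,s-1\}^m}z^\beta f_\beta(\Pi(z)),\qquad\deg_i f_\beta\le L_i-1.\tag{4}
$$

For $\beta^*=(s-1,\dots,s-1)$ we have the stronger bound $\deg_if_{\beta^*}\le L_i-2$. So $f_{\beta^*}$ depends only on the last variable and has degree at most $m-1$.

Choose a small $\varepsilon>0$ and distinct small real numbers $t_\eta$, indexed by $\eta\in\{0,1\}^{m-1}$. Put

$$
u_\eta=(\varepsilon\eta,t_\eta)\in\mathbb R^m,\qquad b_\eta=\prod_{\theta\ne\eta}(t_\eta-t_\theta)^{-1}.
$$

Our points are the $2^{m-1}s^m$ points of the sets $\Pi^{-1}(u_\eta)$. A point $z\in\Pi^{-1}(u_\eta)$ gets the nonzero weight $b_\eta/\prod_i\pi'(z_i)$.

*Condition (C).* By (3) and (4), the weighted sum of $f$ is $\sum_\eta b_\eta f_{\beta^*}(t_\eta)$. By Lagrange interpolation, the weights $b_\eta$ annihilate all polynomials of degree at most $2^{m-1}-2$. Since $m\ge3$, we have $m-1\le2^{m-1}-2$, and the sum vanishes. This is the step that requires $n\ge4$.

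*Condition (R).* Suppose $f$ is singular at all our points. Evaluate (4) on the $s^m$ local branches of $\Pi^{-1}$ near $u_\eta$. The matrix $(z^\beta)$ is a tensor product of invertible Vandermonde matrices. So each $f_\beta$ is a linear combination, with analytic coefficients, of the compositions of $f$ with these branches. Therefore each $f_\beta$ is singular at every $u_\eta$.

Fix $\beta$ and put $g_\eta(t)=f_\beta(\varepsilon\eta,t)$. This polynomial has degree at most $m$ and a double zero at $t_\eta$.

Let $\theta$ differ from $\eta$ in exactly one coordinate. The polynomial $f_\beta$ is affine in that coordinate and singular at $u_\theta$, so $g_\eta(t_\theta)=0$. There are $m-1$ such $\theta$. Hence $g_\eta$ has at least $m+1$ zeros counted with multiplicity, and $g_\eta=0$.

Since $f_\beta$ is affine in each of its first $m-1$ variables, it follows that $f_\beta=0$. Thus $f=0$. ∎

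### Proof of the general estimate in Theorem A(2)

A *cell of level $j\ge0$* is a box

$$\prod_i\big[a_iL_i2^j,\ (a_i+1)L_i2^j\big),\qquad a_i\in\mathbb N.$$

Its set $Q$ of lattice points has size $(m+1)2^{m-1}2^{jm}$ and lies in a translate of $B_{2^j+1}$. By Lemma 4,

$$
\rho(Q)\le\frac{|Q|}{m+1}+O_m(2^{j(m-1)}).\tag{5}
$$

Choose $J$ with $d<2^J\le2d$, and start with the cell of level $J$ at the origin, which contains $D$. Whenever a cell of positive level meets the hyperplane $\sum x_i=d$, split it into its $2^m$ children by successive coordinate cuts. By Lemma 3, $\rho(D)$ is at most the sum of $\rho(D\cap Q)$ over the final cells.

For $j\le J$, the hyperplane meets $O_m((d/2^j)^{m-1})$ cells of level $j$. Indeed, there are that many possibilities for $(a_1,\dots,a_{m-1})$, and $O_m(1)$ values of $a_m$ for each. So there are also $O_m((d/2^j)^{m-1})$ final cells of level $j$.

The final cells meeting the hyperplane have level 0 and contribute $O_m(d^{m-1})$ in total. For every other final cell, $Q$ is contained in $D$ or disjoint from it. By (5), each level contributes an error $O_m(d^{m-1})$. Therefore

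$$
\rho(D)\le\frac{|D|}{m+1}+O_m(d^{m-1}\log d).
$$

Now apply (2), noting that $|D|/(m+1)=\nu(n,d)=d^{n-1}/n!+O_n(d^{n-2})$. ∎

## 5. Four variables

For $n=4$ there is an explicit construction. Its weights are modelled on the cubature formulas of Berens, Schmid and Xu [BSX].

**Proposition 5.** *Let $a=\lceil d/2\rceil+3$. There is a regular cancellation $\sum c_i\ell_i^d=0$ in $S^dK^4$ of length $2\binom a3$, with all $c_i\neq0$. Its powers $\ell_i^{d-1}$ span a space of dimension at least $2\binom{a-3}3$.*

*Proof.* Choose disjoint sets $X,Y$ of $a$ positive real numbers each. Let $P$ and $Q$ be the monic polynomials of degree $a$ with these root sets. For $x\in X\cup Y$ put $\omega(x)=1/(PQ)'(x)$.

For $t=(t_1,t_2,t_3)$, let $\sigma(t)\in K^3$ be the vector of elementary symmetric functions, and let $\delta(t)=\prod_{i<j}(t_i-t_j)$. For each three-element subset $I$ of $X$ or of $Y$, take the point $\sigma(I)$ with weight $\delta(I)^2\prod_{x\in I}\omega(x)$.

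We check (C) and (R) for a polynomial $f(z_1,z_2,z_3)$ of total degree at most $d$. The polynomial $g=\delta^2\cdot(f\circ\sigma)$ is symmetric and has degree at most $d+4\le2a-2$ in each variable.

*Condition (C).* For a univariate polynomial $q$ of degree at most $2a-2$, Lagrange interpolation gives $\sum_X\omega q=-\sum_Y\omega q$. Applying this in each of the three variables gives

$$
\sum_{t\in X^3\cup Y^3}\omega(t_1)\omega(t_2)\omega(t_3)\,g(t)=0.
$$

The left side is six times the sum in (C).

*Condition (R).* Suppose $f$ is singular at all our points. Then $g$ is singular on $X^3\cup Y^3$, where the factor $\delta^2$ handles triples with a repeated entry. Since $P$ and $Q$ are coprime of degree $a$, we can write

$$
g=\sum_{E\in\{P,Q\}^3}E_1(t_1)E_2(t_2)E_3(t_3)\,g_E,
$$

where each $g_E$ has degree less than $a$ in each variable.

Evaluating on $X^3$ shows that $g_{QQQ}$ vanishes on this grid, hence identically. Evaluating the three first derivatives on $X^3$ then gives $g_{PQQ}=g_{QPQ}=g_{QQP}=0$. The same argument on $Y^3$ removes the other four terms. So $g=0$, and hence $f=0$.

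For the last assertion, let $Z$ consist of $a-3$ elements of $X$ and $a-3$ elements of $Y$. For a three-element set $I\subset Z$, the polynomial

$$\prod_{x\in Z\setminus I}(x^3-z_1x^2+z_2x-z_3)$$

has degree at most $d-1$ in $z$. It is nonzero at $\sigma(I)$ and zero at $\sigma(I')$ for every other three-element set $I'\subset Z$. So $2\binom{a-3}3$ of our points impose independent conditions in degree $d-1$. Equivalently, their powers $\ell_i^{d-1}$ are independent. ∎

By Lemma 1, $r_{\max}(4,d)\le2\binom a3=d^3/24+O(d^2)$. This proves the assertions of A(2) for $n=4$.

## 6. Uniform bounds

Let $(G,W)$ be $(\mathrm{GL}(V),S^dV)$ or $(\mathrm{GL}(V)^d,V^{\otimes d})$, and put $N=\dim W$. In both cases $W$ is irreducible. The next proof uses the stationarity argument of Blomenhofer and Casarotti [BC], which we include in full.

**Lemma 6.** *Suppose a cancellation of length $k$ has a tangent span of dimension at least $u\ge1$. Then every element of $W$ has rank at most $kN/u+ku$.*

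*Proof.* Let $U$ be a $u$-dimensional subspace of the tangent span. A union of $G$-translates of a cancellation is again a cancellation. By Lemma 1, it suffices to span $W$ with at most $N/u+u$ translates of $U$.

For $g\in G^j$ put $S(g)=\sum_ig_iU$. Let $s_j$ be its maximal dimension, which is attained on a nonempty Zariski-open set. Put $a_j=s_j+u-s_{j+1}$.

A maximizing $(j+1)$-tuple can be translated so that one entry is the identity. So for general $g\in G^j$ we have $\dim(U+S(g))=s_{j+1}$, and hence $\dim(U\cap S(g))=a_j$. In particular,

$$0=a_0\le a_1\le a_2\le\dots\le u.$$

We claim that $0<a_j=a_{j+1}$ implies $s_j=N$. Take a general tuple $(g_1,\dots,g_{2j})$. For every window of $j$ or $j+1$ consecutive entries, the intersection of the corresponding sum with $U$ has dimension $a_j$. Nested windows therefore give the same intersection. Sliding the window gives

$$U\cap S(g_1,\dots,g_j)=U\cap S(g_{j+1},\dots,g_{2j}).$$

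Fixing the first $j$ entries, we obtain a vector $v\neq0$ that lies in $S(g)$ for all $g$ in a nonempty Zariski-open set $\Omega\subset G^j$. Then $\gamma v\in S(g)$ for $\gamma\in G$ and $g\in\gamma\Omega$. By irreducibility, finitely many vectors $\gamma v$ span $W$. The corresponding open sets $\gamma\Omega$ intersect, which proves the claim.

Let $j_0$ be the first index with $a_{j_0}>0$. Then $j_0u=s_{j_0}\le N$. Two consecutive terms among $a_{j_0},\dots,a_{j_0+u}\in\{1,\dots,u\}$ are equal. By the claim, $s_j=N$ for some $j<N/u+u$. ∎

### Removing the logarithm in Theorem A(2) for $n\ge8$

Regard the cancellation of Proposition 5 as one in $n$ variables. Its length is $k=d^3/24+O(d^2)$. Its tangent span is the direct sum of $S^dK^4$ and the spaces $y\cdot\operatorname{span}\{\ell_i^{d-1}\}$, where $y$ runs over the $n-4$ new variables. So its dimension is $u=nd^3/24+O_n(d^2)$. Lemma 6 gives

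$$r_{\max}(n,d)\le\big(1+O_n(1/d)\big)\,\nu(n,d)+O_n(d^6).$$

For $n\ge8$ the right side is $\nu(n,d)+O_n(d^{n-2})$. ∎

### Proof of Theorem A(3)

For independent linear forms $x,y$, the finite-difference identity

$$\sum_{i=0}^{d+1}(-1)^i\binom{d+1}i(x+iy)^d=0\tag{6}$$

is a cancellation of length $d+2$. Its tangent span is $S^{d-1}\langle x,y\rangle\cdot V$, which has dimension $(d+1)+(n-2)d$. Lemma 6 with $u=(n-1)d$ gives

$$
\frac{r_{\max}(n,d)}{\nu(n,d)}\le\frac{n(d+2)}{(n-1)d}+\frac{n^2d(d+2)}{N}.
$$

The first term is $1+O(1/n+1/d)$. For the second, put $\mu=\min(d,n-1)\ge3$, so that $N=\binom{n+d-1}{\mu}$.

- If $\mu\ge5$, then $N\ge\binom{n+d-1}5$ and the numerator is $O((n+d)^4)$.
- If $\mu\le4$, then $N\ge\binom{n+d-1}3$ and the numerator is $O((n+d)^2)$.

In both cases the second term is $O(1/(n+d))$. ∎

### Proof of Theorem B(2)

Use (6) with $(e_1+ie_2)^{\otimes d}$ in place of $(x+iy)^d$. The tangent span contains every tensor having an arbitrary vector in one position $f$ and a symmetric tensor on $\langle e_1,e_2\rangle$ in the other positions.

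For $J\subset\{1,\dots,d\}$, let $e_J$ be the basis tensor with $e_2$ in the positions $J$ and $e_1$ elsewhere. Placing $e_2$ in position $f$ gives the vectors

$$\sum_{|J|=j,\ f\in J}e_J\qquad(1\le f\le d,\ 1\le j\le d-1).$$

These $d(d-1)$ vectors are independent. Indeed, if $\sum_{f\in J}\lambda_f=0$ for all $j$-element sets $J$, then all the $\lambda_f$ are equal, and hence zero.

Placing $e_a$ with $a\ge3$ in position $f$ gives $(n-2)d^2$ further independent vectors. So we may take $u=(n-1)d(d-1)$ in Lemma 6. It gives

$$
\frac{t_{\max}(n,d)}{\tau(n,d)}\le\frac{(d+2)(d+1)}{d(d-1)}+O(d^4n^{2-d})=1+O(1/d),
$$

uniformly for $n\ge2$. ∎

### The limits in Theorems A and B

Fix $\varepsilon>0$. By A(3), there is an $M$ such that $r_{\max}/\nu\le1+\varepsilon$ whenever $n,d\ge M$. For each of the finitely many $d<M$, A(1) gives the same inequality for all large $n$. For each of the finitely many $n$ with $4\le n<M$, A(2) gives it for all large $d$. So it fails for only finitely many pairs $(n,d)$. Together with (1), this proves the limit in Theorem A.

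The limit in Theorem B follows in the same way from B(1) and B(2). ∎
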